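\documentclass[12pt,leqno]{article}
\usepackage{amsmath,amsthm,amssymb}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\def\R{\mathbb R}\def\C{\mathbb C}\def\P{\mathbb P}\def\V{\mathbb V}
\def\B{\mathcal B}\def\E{\mathcal E}\def\Q{\mathcal Q}
\def\d{\mathrm d}\def\e{\mathrm e}\def\i{\mathrm i}
\def\<{\langle}\def\>{\rangle}

\title{\bf Anharmonic Networks of Arbitrary Topology: Exponential Ergodicity and Non-Existence of Steady States}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
Polynomial oscillators are considered on an arbitrary connected graph, with Langevin heat baths at an arbitrary non-empty set of vertices and with interactions growing at least as fast as the pinning. For generic leading coefficients, exponential ergodicity is established at all temperatures. Genericity cannot be dropped: a hypoelliptic network of four oscillators with uniformly convex quartic potentials is constructed which has no invariant probability measure between two baths of finite temperature.
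\end{abstract}

\section{Introduction}

Let $n\ge2$, let $\E$ be the edge set of a connected simple graph on $\{1,\dots,n\}$, and let $\B$ be a non-empty set of vertices. Orient the edges and write $r_e=q_j-q_i$ for $e=(i,j)$. Given
$$H(q,p)=\tfrac12|p|^2+U(q),\qquad U(q)=\sum_{i=1}^nU_i(q_i)+\sum_{e\in\E}W_e(r_e),$$
consider the degenerate SDE for $z_t=(q(t),p(t))\in\R^{2n}$:
\begin{equation}\label{E}
\begin{cases}\d q_i=p_i\,\d t,\\
\d p_i=-\big(\partial_iU(q)+\gamma_ip_i\big)\d t+\sqrt{2\gamma_iT_i}\,\d w_i(t),\quad 1\le i\le n.\end{cases}
\end{equation}
Here the $w_i$ are independent Brownian motions, $\gamma_i,T_i>0$ for $i\in\B$, and $\gamma_i=T_i=0$ otherwise. The potentials are polynomials, and the pinning $U_i$ grows no faster than the interaction $W_e$; see $(A_1)$ below.

This stochastic Hamiltonian system is a standard model of heat conduction \cite{BLR}. Its invariant probability measures are called steady states. If all baths have the same temperature, the Gibbs measure is one. Otherwise no formula is available, and even existence is a problem. We ask whether a steady state exists when nothing is assumed on the shape of the network or the position of the baths. The following is known.

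When the graph is a chain with baths at its ends, existence, uniqueness and exponential convergence are proved in \cite{EPR,EH,RT,Ca}; see \cite{Lu} for recent estimates on weakly anharmonic chains. Eckmann \cite{Ec} points out that these methods do not cover geometries such as parallel strands. When the network is harmonic or nearly so, general graphs are handled by Kalman's condition \cite{EZ,Ra}. When it is strongly anharmonic, Cuneo and Eckmann \cite{CE} verify H\"ormander's condition for very general graphs. This gives uniqueness of the steady state, but leaves its existence open.

To our knowledge, the most general existence theorem is that of Cuneo, Eckmann, Hairer and Rey-Bellet \cite{CEHR}. Its Condition C1 requires that $\B$ can be enlarged to the whole graph by repeatedly adding a vertex which is the \emph{only} outside neighbour of a vertex already obtained. As remarked there, such networks are in effect almost one-dimensional. The condition already fails for a square with baths at opposite corners. On the negative side, Hairer \cite{Ha} proves non-existence in a model where one bath has infinite temperature, i.e.\ noise without friction. We know of no earlier example of a network with confining polynomial potentials and finite temperatures having no steady state.

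Our method resembles the scheme of Ren, Grothaus and Wang \cite{RGW} for degenerate SDEs with unknown invariant measure. They remove the part of the drift which obstructs a Lyapunov estimate by adding the solution of an auxiliary linear equation (Zvonkin's transform), estimate the transformed Lyapunov function, and apply Harris' theorem. In \cite{RGW} the obstructing term is singular. Here it oscillates rapidly at high energy, and we solve the auxiliary equation along the limiting Hamiltonian flow. Correctors of this kind were used for short oscillator chains in \cite{HM,Ha}. Depending on the network, the corrected energy has negative or positive drift.

In Section 2 we show that a steady state exists if no complex nonlinear normal mode is hidden from the baths, and deduce exponential ergodicity for every graph, every $\B$ and generic leading coefficients. In Section 3 we show that a hidden mode can destroy the steady state. Hence Condition C1 can be removed from \cite{CEHR} for generic polynomial potentials, but not for all of them, even under H\"ormander's condition.

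\section{Exponential ergodicity}

Let $e_1,\dots,e_n$ be the standard basis and $\Gamma={\rm diag}(\gamma_i)$. The generator of \eqref{E} is
$$L=X_0+\sum_{b\in\B}\gamma_bT_b\partial_{p_b}^2,\qquad X_0=p\cdot\nabla_q-(\nabla U+\Gamma p)\cdot\nabla_p.$$
The letters $c,C$ denote positive constants which may change from line to line.

\begin{enumerate}
\item[$(A_1)$] There are integers $k\ge2$ and $1\le l\le k$ and a non-empty set $\mathcal P$ of vertices with the following properties. Each $W_e$ is a polynomial with leading term $\kappa_er^{2k}$, $\kappa_e>0$. Each $U_i$ is a polynomial of degree at most $2l$, whose coefficient $u_i$ of $q_i^{2l}$ is positive for $i\in\mathcal P$ and zero otherwise.
\end{enumerate}
Adding a constant, we assume $U\ge0$. Since the graph is connected, comparison of $U$ with $\sum\kappa_er_e^{2k}+\sum u_iq_i^{2l}$ gives
\begin{equation}\label{CO}
\sum_e|r_e|^{2k}+|q|^{2l}\le C(1+U),\qquad q\cdot\nabla U\ge U-C.
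\end{equation}
Moreover $LH=\sum_b\gamma_b(T_b-p_b^2)\le C$. So \eqref{E} is well-posed and non-explosive. Let $P_t$ be its Markov semigroup.

The homogeneous part of $U$ of degree $2k$ is
$$U_\infty(q)=\sum_{j\in J}c_j(\ell_j\cdot q)^{2k}.$$
The index set $J$ consists of the edges, with $\ell_e\cdot q=r_e$ and $c_e=\kappa_e$, and, if $l=k$, also of the vertices $i\in\mathcal P$, with $\ell_i=e_i$ and $c_i=u_i$. Let $\V\subset\C^n$ be the complex span of the $\ell_j$. Thus $\V=\C^n$ if $l=k$, and $\V=\{\sum q_i=0\}$ if $l<k$. The dot product is extended bilinearly.

\begin{enumerate}
\item[$(A_2)$] There are no $q\in\V\setminus\{0\}$ and $\mu\in\C$ such that
$$\nabla U_\infty(q)=\mu q,\qquad \mu q_b=0\ \text{ for all }b\in\B.$$
\item[$(A_3)$] The smallest Lie algebra $\mathfrak g$ of vector fields which contains $\partial_{p_b}$, $b\in\B$, and is stable under $[\,\cdot\,,X_0]$ spans $\R^{2n}$ at every point.
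\end{enumerate}
Condition $(A_2)$ is a nonlinear analogue of the Hautus eigenvector test in linear control theory. Condition $(A_3)$ is H\"ormander's condition, under which $P_t$ is strong Feller.

\subsection{Main result and example}

Write $T_{\max}=\max_bT_b$ and $\|\nu\|_V=\sup_{|f|\le V}|\nu(f)|$.

\begin{thm}\label{T1}
Assume $(A_1)$ and let $0<\theta<1/T_{\max}$.
\begin{enumerate}
\item[$(1)$] If $(A_2)$ holds, then $P_t$ has an invariant probability measure $\pi$ with $\pi(\e^{\theta H})<\infty$.
\item[$(2)$] If $(A_2)$ and $(A_3)$ hold, then $\pi$ is the only invariant probability measure, it has a smooth density, and
\begin{equation}\label{EX}
\|P_t(z,\cdot)-\pi\|_{\e^{\theta H}}\le C\e^{\theta H(z)-ct},\qquad t\ge0,\ z\in\R^{2n}.
\end{equation}
\item[$(3)$] There is a non-zero real polynomial $\mathcal R$, depending only on the graph and on $\B,\mathcal P,k,l$, such that $(A_2)$ and $(A_3)$ hold whenever $\mathcal R((c_j)_{j\in J})\ne0$. For such leading coefficients, \eqref{EX} holds for all lower order coefficients, frictions and temperatures.
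\end{enumerate}
\end{thm}

\paragraph{Example 2.1.} Take a box in $\mathbb Z^d$, $d\ge2$, with baths only at two opposite corners. Let $U_i(q)=q^2/2$ and $W_e(r)=r^2/2+\kappa_er^4$, where the $\kappa_e>0$ are independent random variables with densities. Condition C1 of \cite{CEHR} fails. By Theorem \ref{T1}, almost every such Fermi--Pasta--Ulam crystal is exponentially ergodic at all temperatures, however weak the disorder.

\subsection{Proofs}

We use the following consequence of Harris' theorem \cite[Theorem 3.1]{CEHR}. Let $U\ge0$ be smooth, let $H$ have compact level sets, let $\e^{-H}$ be integrable, and let $0<\theta<1/T_{\max}$. If
\begin{equation}\label{H2}
P_{t_*}\e^{\theta H}\le\tfrac12\e^{\theta H}+C1_K
\end{equation}
for some $t_*>0$ and some compact $K$, then the conclusion of (1) holds. If in addition $(A_3)$ holds, so does the conclusion of (2).

As in \cite{RT,Ca,CEHR}, high energies are governed by
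$$h=\tfrac12|p|^2+U_\infty(q),\qquad \Xi=p\cdot\nabla_q-\nabla U_\infty\cdot\nabla_p.$$
One has to show that every non-trivial orbit of $\Xi$ moves some bath vertex. In those papers this is done vertex by vertex, which is where the topology enters. We show instead that a hidden orbit forces a hidden complex normal mode. Steps (b) and (c) below are Bott's vanishing argument for foliations \cite{Bo}; see \cite{Jo,DG} for related statements.

\begin{lem}\label{L1}
Assume $(A_1)$ and $(A_2)$. If a real orbit of $\Xi$ satisfies $p_b=0$ for all $b\in\B$ on a time interval of positive length, then $h=0$ on this orbit.
\end{lem}

\begin{proof}
(a) Suppose $h>0$. By analyticity, $p_b=0$ for all times. If $l<k$, then $q_b$ is constant and all $r_e$ are bounded, so $\sum q_i$ is bounded and the conserved quantity $\sum p_i$ vanishes. After translating $q$ in this case, we may assume that the orbit lies in $\V\times\V$. Therefore
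$$Z=\{z\in\V\times\V:\ (\Xi^mp_b)(z)=0\ \text{ for all }m\ge0,\ b\in\B\}$$
is a complex algebraic set containing a non-zero point. It is invariant under the local holomorphic flow of $\Xi$ and under the dilations $(q,p)\mapsto(sq,s^kp)$, $s\in\C^*$.

Among the algebraic subsets of $Z$ which have both invariances and contain a non-zero point, choose a minimal one $Y$. Its singular locus is a proper algebraic subset with both invariances, hence is contained in $\{0\}$. Let $M$ be a connected component of $Y\setminus\{0\}$. It is a complex manifold, of dimension $m+1$ say. The holomorphic fields $\Xi$ and
$$E=q\cdot\nabla_q+kp\cdot\nabla_p$$
are tangent to $M$, and $E$ does not vanish.

If $\Xi=sE$ at a point of $M$, then $p=sq$ and $\nabla U_\infty(q)=-ks^2q$ there, with $q\neq0$ and $sq_b=p_b=0$. This contradicts $(A_2)$. So $\Xi$ and $E$ are linearly independent everywhere on $M$, and $m\ge1$.

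(b) Let $\rho=\sum_i(|q_i|^{2k}+|p_i|^2)$. Then $S=M\cap\{\rho=1\}$ is a compact oriented manifold without boundary, of dimension $2m+1$. Call a smooth $(1,0)$-form $\omega$ on $M$ \emph{admissible} if it is dilation invariant and $\omega(E)=1$, and set
$$I(\omega)=\int_S\omega\wedge(\d\omega)^m.$$
Call a form \emph{horizontal} if its contractions with $E$ and $\bar E$ vanish. Such a form is a form on $TM/\C E$, which has real rank $2m$, so it vanishes if its degree exceeds $2m$. By Cartan's formula, $\d\omega$ is horizontal for admissible $\omega$.

If $\omega,\omega_0$ are admissible, then $\beta=\omega-\omega_0$ is horizontal. With $\Sigma=\sum_{j=0}^{m-1}(\d\omega)^j\wedge(\d\omega_0)^{m-1-j}$ we have
$$\omega\wedge(\d\omega)^m-\omega_0\wedge(\d\omega_0)^m=\beta\wedge(\d\omega)^m+\d\omega_0\wedge\beta\wedge\Sigma-\d(\omega_0\wedge\beta\wedge\Sigma).$$
The first two terms on the right are horizontal of degree $2m+1$. Thus $I(\omega)=I(\omega_0)$ by Stokes' theorem.

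The form $\omega_0=k^{-1}\partial\log\rho$ is admissible. Up to a non-zero constant, $\d\omega_0$ is the pull-back of the Fubini--Study form under
$$(q,p)\mapsto[q_1^k:\dots:q_n^k:p_1:\dots:p_n].$$
The fibres of this holomorphic map are finite unions of dilation orbits, so it has rank $m$ somewhere on $M$. Hence $\omega_0\wedge(\d\omega_0)^m$ is, on $S$, a non-zero constant times a non-negative density which is not identically zero. Consequently $I(\omega)\ne0$ for every admissible $\omega$.

(c) The Hermitian metric $\rho^{-1/k}|\d q|^2+\rho^{-1}|\d p|^2$ and the line field $\C\Xi$ are dilation invariant. Let $E'\neq0$ be the component of $E$ orthogonal to $\Xi$. Then $\omega=(\,\cdot\,,E')/(E',E')$ is admissible and $\omega(\Xi)=0$.

The horizontal form $(\d\omega)^m$ has degree $2m$, hence type $(m,m)$, so it equals $(\bar\partial\omega)^m$. Since $\Xi$ is holomorphic,
$$\iota_\Xi\bar\partial\omega=-\bar\partial(\omega(\Xi))=0.$$
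So $(\d\omega)^m$ is a form of top degree on $TM/\C E$ annihilated by a non-zero vector, and must vanish. This gives $I(\omega)=0$, contrary to (b).
\end{proof}

\begin{proof}[Proof of Theorem \ref{T1}]
(a) The corrector. Assume $(A_2)$. Fix $0<\theta_1<\theta<\theta_2<1/T_{\max}$ and put
$$D=\sum_{b\in\B}\gamma_b(1-\theta_2T_b)p_b^2.$$
Let $\Phi_s$ be the flow of $\Xi$ on $\R^{2n}$. On $\{h>0\}$ define $t_h=h^{-(k-1)/(2k)}$ and
$$g_0=\int_0^{t_h}\Big(1-\frac s{t_h}\Big)D\circ\Phi_s\,\d s,\qquad \bar D=\frac1{t_h}\int_0^{t_h}D\circ\Phi_s\,\d s.$$
Integration by parts gives $\Xi g_0=\bar D-D$.

The functions $g_0$ and $\bar D$ are smooth and homogeneous under positive dilations, of degrees $k+1$ and $2k$. They depend only on $p$ and the projection of $q$ to $\V$, and $\{h=1\}$ is compact in these variables. By Lemma \ref{L1}, $\bar D\ge c_0h$ for some $c_0>0$.

Let $g=\chi(h)g_0$, where $0\le\chi\le1$ is smooth, vanishes on $[0,1/2]$ and equals $1$ on $[1,\infty)$. Then
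\begin{gather*}
\Xi g\ge c_0h-D-C,\\
|g|\le C(1+h)^{\frac{k+1}{2k}},\qquad|\nabla_pg|\le C(1+h)^{\frac1{2k}},\qquad|\nabla_p^2g|\le C.
\end{gather*}
By \eqref{CO}, $h\le C(1+H)$. Also $|\nabla(U-U_\infty)|$ is $O(H^{1-1/k})$ if $l=k$, and $O(H^{1-1/k}+H^{1-1/(2l)})$ if $l<k$. In both cases
$$Lg=\Xi g+o(H)\qquad\text{as }H\to\infty.$$

(b) The Lyapunov estimate. For small $\varepsilon>0$ let $G=H-g+\varepsilon\,q\cdot p$. For $\vartheta\in[\theta_1,\theta_2]$ we have $L\e^{\vartheta G}=\vartheta\e^{\vartheta G}N_\vartheta$, where by (a) and \eqref{CO}
\begin{align*}
N_\vartheta&=LG+\vartheta\sum_b\gamma_bT_b(\partial_{p_b}G)^2\\
&\le-c_0h+\varepsilon(|p|^2-U)+C\varepsilon|q||p|+C\varepsilon^2|q|^2+o(H).
\end{align*}
Since $|q|^2\le C(1+U)$ and $h\ge|p|^2/2$, for small $\varepsilon$ we obtain $N_\vartheta\le C-cH$, uniformly in $\vartheta$. As $|G-H|\le C\varepsilon H+o(H)$, we may also arrange that
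$$\theta_2G\ge\theta H-C,\qquad\theta_1G\le\theta'H+C\quad\text{for some }\theta'<\theta.$$

Let $\vartheta(t)$ increase linearly from $\theta_1$ to $\theta_2$ on $[0,t_*]$. For large $t_*$ we have $(\partial_t+L)\e^{\vartheta(t)G}\le C$. By It\^o's formula, localization and Fatou's lemma,
$$P_{t_*}\e^{\theta H}\le CP_{t_*}\e^{\theta_2G}\le C(\e^{\theta_1G}+t_*)\le C\e^{\theta'H}.$$
This implies \eqref{H2}, and proves (1) and (2).

(c) Genericity of $(A_2)$. Allow complex coefficients $(c_j)\in\C^J$, and suppose that $(q,\mu)$ violates $(A_2)$. The set $J_1=\{j:\ell_j\cdot q\ne0\}$ is non-empty, because $\V$ is spanned by the real vectors $\ell_j$. Fix $J_1$, let $\V_1={\rm span}_\C\{\ell_j:j\in J_1\}$, and let $r=\dim\V_1$. By scaling we may require $\ell_{j_0}\cdot q=1$ for a fixed $j_0\in J_1$.

For given $(q,\mu)$, the solutions $(c_j)$ of
$$2k\sum_{j\in J_1}c_j(\ell_j\cdot q)^{2k-1}\ell_j=\mu q$$
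form an affine space of codimension $r$. We claim that $(q,\mu)$ ranges in an algebraic set of dimension at most $r-1$.

If $\mu=0$, then $q$ lies in $\{q\in\V:\ell_j\cdot q=0,\ j\notin J_1\}$. This space has dimension $\dim\V-{\rm rank}\{\ell_j:j\notin J_1\}\le r$, and the normalization removes one dimension.

If $\mu\ne0$, fix $b\in\B$. Then $q$ lies in
$$\V_2=\{q\in\V_1:\ q_b=0,\ \ \ell_j\cdot q=0\text{ for }j\notin J_1\}.$$
It suffices to show $\V_2\ne\V_1$, since the normalization compensates for the parameter $\mu$. Let $\mathcal S$ be the union of the supports of the $\ell_j$, $j\in J_1$. If $b\in\mathcal S$, one of these $\ell_j$ has non-zero $b$-th component. Otherwise some edge $e$ joins a vertex $i\in\mathcal S$ to a vertex outside $\mathcal S$. Then $e\notin J_1$, and $\ell_e\cdot\ell_j=\pm1$ for any $j\in J_1$ whose support contains $i$. In either case some $\ell_j$ lies in $\V_1\setminus\V_2$, and the claim follows.

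So the coefficients violating $(A_2)$ lie in finitely many projections of constructible sets of dimension at most $|J|-1$. They are therefore zeros of a non-zero polynomial $\mathcal R_0$.

(d) Genericity of $(A_3)$. We use the Vandermonde idea of \cite{CE} to show that $(A_3)$ holds if the $\kappa_e$ are distinct. Let $\mathbb W=\{w\in\R^n:w\cdot\nabla_p\in\mathfrak g\}$. For $w\in\mathbb W$,
$$[w\cdot\nabla_p,X_0]=w\cdot\nabla_q-\Gamma w\cdot\nabla_p,$$
so $w\cdot\nabla_q\in\mathfrak g$. It remains to prove $\mathbb W=\R^n$.

Let $e_v,w\in\mathbb W$. Bracket $X_0$ once with $w\cdot\nabla_q$ and $2k-2\ge2$ times with $\partial_{q_v}$. The result is a constant field, and after subtracting a multiple of $e_v$ we find
$$\sum_{i\sim v}\kappa_{\{v,i\}}(w_i-w_v)e_i\in\mathbb W.$$
Starting from $w=e_v$ and iterating gives $\sum_{i\sim v}\kappa_{\{v,i\}}^me_i\in\mathbb W$ for all $m\ge1$. Hence $e_i\in\mathbb W$ for every neighbour $i$ of $v$, and $\mathbb W=\R^n$ by connectedness.

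Thus (3) holds with $\mathcal R=|\mathcal R_0|^2\prod_{e\ne e'}(\kappa_e-\kappa_{e'})$.
\end{proof}

\section{Non-existence of steady states}

In this section $n=4$, $\B=\{1,2\}$, and
\begin{equation}\label{NET}
U(q)=\sum_{i=1}^4W_2(q_i)+\sum_{b=1,2}\big\{W_b(q_b-q_3)+W_b(q_4-q_b)\big\}+W_0(q_4-q_3),
\end{equation}
where
\begin{gather*}
W_1(r)=\frac\kappa2r^4+\frac{r^3}4+\frac{r^2}2,\qquad W_2(r)=\frac\delta2r^4+\frac{r^2}2,\\
W_0(r)=\frac{1-\kappa-2\delta}{16}r^4-\frac{r^3}{16}+\frac{r^2}2.
\end{gather*}
We shall take $\delta>0$ small and $\kappa$ close to $1/3$. Then all three potentials are uniformly convex, and $(A_1)$ holds with $k=l=2$. The normal mode $(0,0,-1,1)$ violates $(A_2)$.

\subsection{Main result}

\begin{thm}\label{T2}
There exist $\delta,\kappa$ as above and $\gamma_1,\gamma_2>0$ for which \eqref{NET} satisfies $(A_3)$ and the following holds. There are constants $c_1>0$ and $c_2\in\R$ such that, whenever $T_1,T_2>0$ and $\Pi:=c_1T_1-c_2T_2>0$,
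$$\P_z\Big(\lim_{t\to\infty}H(z_t)=\infty\Big)=1,\qquad\P_z\Big(\lim_{t\to\infty}\frac{H(z_t)}t=\Pi\Big)>0,\qquad z\in\R^8.$$
In particular, \eqref{E} has no invariant probability measure when $T_1/T_2$ is large enough.
\end{thm}

The example satisfies all hypotheses of the main theorem of \cite{CEHR} except C1. We make no claim about it when $T_1/T_2$ is close to $1$.

The mechanism is a classical counterpart of the maser viewed as a heat engine \cite{SS}. The hidden mode modulates the stiffness of the other modes. A resonance carries action from a mode heated by the first bath to a slower mode cooled by the second, and the energy difference goes to the hidden mode. All frequencies scale alike with the amplitude, so the resonance persists as the energy grows.

\subsection{Proofs}

Make the orthogonal change of variables
$$X=\frac{q_4-q_3}{\sqrt2},\qquad y=\Big(q_1,q_2,\frac{q_3+q_4}{\sqrt2}\Big),$$
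with conjugate momenta $Y\in\R$ and $\eta\in\R^3$. From now on $e_1,e_2,e_3$ is the basis of $\R^3$, $\Gamma={\rm diag}(\gamma_1,\gamma_2,0)$, and $v_b=e_b-e_3/\sqrt2$. Then
$$q_b-q_3=X/\sqrt2+v_b\cdot y,\qquad q_4-q_b=X/\sqrt2-v_b\cdot y.$$
In the expansion of \eqref{NET} the terms in $X^3$ cancel, and we get
\begin{equation}\label{UU}
U=\tfrac14X^4+\tfrac52X^2+\tfrac12\,y\cdot(X^2A+XB)y+\tilde U(y),
\end{equation}
where $\tilde U$ is an even quartic polynomial and
$$A=6\kappa\,v_1v_1^*+\delta(6v_2v_2^*+3e_3e_3^*),\qquad B=\tfrac3{\sqrt2}\,v_1v_1^*.$$

Let $x(\tau)$ solve $x''=-x^3$ with $x(0)=1$, $x'(0)=0$, and let $\ell$ be its first positive zero. Then $x$ is even, $x(\tau+2\ell)=-x(\tau)$, and $2x'^2+x^4=1$. Write $\<F\>=\lim_{t\to\infty}t^{-1}\int_0^tF\,\d\tau$. Integration by parts gives $\<x'^2\>=\<x^4\>$, so $\<x'^2\>=1/3$.

Let $\lambda_1\ge\lambda_2\ge\lambda_3>0$ be the eigenvalues of $A$, with orthonormal eigenvectors $f_j=(f_{j1},f_{j2},f_{j3})$. The first lemma tunes the resonance.

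\begin{lem}\label{L2}
For all small $\delta$ there is $\kappa=\kappa(\delta)$, tending to $1/3$ as $\delta\to0$, and there are complex functions $\varphi_1,\varphi_2,\varphi_3$ with
$$\varphi_j''+\lambda_jx^2\varphi_j=0,\qquad{\rm Im}(\bar\varphi_j\varphi_j')=1,\qquad\varphi_j(\tau+2\ell)=\rho_j\varphi_j(\tau),$$
such that the following hold.
\begin{enumerate}
\item[$(1)$] $-\rho_1=\rho_2=\e^{\i\vartheta_2}$ and $\rho_3=\e^{\i\vartheta_3}$, where $0<\vartheta_3<\vartheta_2<\pi/2$.
\item[$(2)$] $f_{11}f_{21}f_{31}f_{22}\ne0$, and $\beta:=\frac12(f_1\cdot Bf_2)\<x\bar\varphi_1\varphi_2\>$ is real and non-zero.
\item[$(3)$] With $M_j=\<|\varphi_j|^2\>$ and $K_j=\<|\varphi_j'|^2\>$,
$$\Lambda:=1-f_{31}^2M_3K_3-(f_{11}^2M_1+f_{21}^2M_2)\frac{f_{12}^2K_1+f_{22}^2K_2}{f_{12}^2+f_{22}^2}>0.$$
\end{enumerate}
\end{lem}

\begin{proof}
(a) The matrix $A$. We have $|v_1|^2=3/2$. In the orthonormal basis $e_2,(e_1+\sqrt2e_3)/\sqrt3$ of $v_1^\perp$, the compression of $6v_2v_2^*+3e_3e_3^*$ is
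$$\begin{pmatrix}6&-2\sqrt3\\-2\sqrt3&4\end{pmatrix}.$$
Its eigenvalues are $5\pm\sqrt{13}$, and its eigenvectors have no zero entry. So as $\delta\to0$, uniformly for $\kappa$ near $1/3$,
$$\lambda_1=9\kappa+O(\delta),\quad\lambda_2\sim(5+\sqrt{13})\delta,\quad\lambda_3\sim(5-\sqrt{13})\delta,\quad f_{11}^2\to\tfrac23,$$
and $f_{21}^2,f_{31}^2,f_{22}^2$ have positive limits. The first two rows of $Af_j=\lambda_jf_j$ read
$$6\kappa\,v_1\cdot f_j=\lambda_jf_{j1},\qquad6\delta\,v_2\cdot f_j=\lambda_jf_{j2}.$$
Hence $f_1\cdot Bf_2\ne0$ and $f_{12}=O(\delta)$.

(b) Floquet solutions. Let $C_\lambda$ and $S_\lambda$ be the even and odd solutions of $\varphi''+\lambda x^2\varphi=0$ with $C_\lambda(0)=S_\lambda'(0)=1$. For $\varsigma>0$, the solution $\varphi=\varsigma C_\lambda+\i\varsigma^{-1}S_\lambda$ satisfies ${\rm Im}(\bar\varphi\varphi')=1$ and $\varphi(-\tau)=\bar\varphi(\tau)$. If ${\rm Re}(\bar\varphi\varphi')(\ell)=0$, then $\varphi'/\varphi$ takes the same value at $\pm\ell$, so that
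$$\varphi(\tau+2\ell)=\rho\varphi(\tau),\qquad\rho=\varphi(\ell)/\bar\varphi(\ell).$$
We apply this in two regimes. The means of $|\varphi|^2$ and $|\varphi'|^2$ may be computed on $[-\ell,\ell]$.

First let $\lambda\downarrow0$. Here $C_0=1$, $S_0=\tau$ and $C_\lambda'(\tau)=-\lambda\int_0^\tau x^2C_\lambda$. Take
$$\varphi=\frac{C_\lambda+\i sS_\lambda}{\sqrt s},\qquad s=\Big(-\frac{C_\lambda C_\lambda'}{S_\lambda S_\lambda'}(\ell)\Big)^{1/2}\sim\sqrt{\lambda\<x^2\>}.$$
Then $\rho=\e^{\i\vartheta(\lambda)}$, and since $C_\lambda'=O(s^2)$,
\begin{equation}\label{F0}
\vartheta(\lambda)=2\arctan\frac{sS_\lambda(\ell)}{C_\lambda(\ell)}\sim2\ell s,\qquad\<|\varphi|^2\>\sim\frac1s,\qquad\<|\varphi'|^2\>\sim s.
\end{equation}

Next let $\lambda\downarrow3$. Here $C_3=x+\tau x'$ and $S_3=-x'$, so
$$C_3(\ell)=-\ell/\sqrt2,\quad C_3'(\ell)=-\sqrt2,\quad S_3(\ell)=1/\sqrt2,\quad S_3'(\ell)=0.$$
The Wronskian identity
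$$S_\lambda'(\ell)S_3(\ell)=-(\lambda-3)\int_0^\ell x^2S_\lambda S_3$$
shows that $S_\lambda'(\ell)<0$ for $\lambda$ slightly above $3$. So we may take
$$\varphi=\frac{sC_\lambda+\i S_\lambda}{\sqrt s},\qquad s=\Big(-\frac{S_\lambda S_\lambda'}{C_\lambda C_\lambda'}(\ell)\Big)^{1/2}\to0.$$
Then $\rho=-\e^{\i\tilde\vartheta(\lambda)}$, and
\begin{equation}\label{F3}
\tilde\vartheta(\lambda)=2\arctan\frac{-sC_\lambda(\ell)}{S_\lambda(\ell)}\sim2\ell s,\quad\<|\varphi|^2\>\sim\frac1{3s},\quad\<|\varphi'|^2\>=O\Big(\frac1s\Big).
\end{equation}

(c) Tuning. Extend $\tilde\vartheta$ continuously by $0$ to $\lambda\le3$, and fix a small $\varepsilon>0$. For small $\delta$, the continuous function $\kappa\mapsto\tilde\vartheta(\lambda_1)-\vartheta(\lambda_2)$ is negative at $1/3-\varepsilon$ and positive at $1/3+\varepsilon$. Let $\kappa(\delta)$ be a zero. Since $0<\vartheta(\lambda_2)\to0$, we have $\lambda_1>3$ and $\lambda_1\to3$, so $\kappa(\delta)\to1/3$.

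Use the second construction for $\varphi_1$ and the first for $\varphi_2,\varphi_3$, with parameters $s_1,s_2,s_3$. Then (1) holds, and $s_1\sim s_2\asymp\sqrt\delta$.

The function $x\bar\varphi_1\varphi_2$ has period $2\ell$ and odd imaginary part. So its mean is real, and equals
$$\frac1{2\ell\sqrt{s_1s_2}}\int_{-\ell}^\ell x\,(s_1C_{\lambda_1}C_{\lambda_2}+s_2S_{\lambda_1}S_{\lambda_2})\,\d\tau.$$
As $\delta\to0$ this tends to
$$\frac1{2\ell}\int_{-\ell}^\ell x\,(x+\tau x'-\tau x')\,\d\tau=\<x^2\>>0.$$
Together with (a), this proves (2).

Finally, \eqref{F0} and \eqref{F3} give
$$M_2K_2\to1,\quad M_3K_3\to1,\quad M_1K_2\to\tfrac13,\quad f_{12}^2K_1=O(\delta^{3/2})=o(K_2).$$
As $\sum_jf_{j1}^2=1$ and $f_{11}^2\to2/3$, it follows that $\Lambda\to\frac23(1-\frac13)=\frac49$.
\end{proof}

Fix such $\delta$ and $\kappa$. For $(X,Y)\ne0$ introduce smooth coordinates $a>0$, $\tau\in\R/4\ell\mathbb Z$ and $\zeta=(\xi,\eta)\in\R^6$ by
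$$X=ax(\tau),\qquad Y=a^2x'(\tau),\qquad\xi=ay.$$
Let $\mathcal T=\{a\ge a_0,\ |\zeta|\le a\}$ with $a_0\ge1$. By \eqref{UU}, $H=a^4/4+O(a^2)$ on $\mathcal T$. We now correct the energy by solving a linear equation in $(\tau,\zeta)$.

\begin{lem}\label{L3}
There exist $\gamma_1,\gamma_2,c_1>0$ and $c_2\in\R$ with the following property. For any $T_1,T_2>0$ there are $a_0$ and smooth functions $V,G$ on $\{a>0\}$ such that, on $\mathcal T$,
\begin{gather}
V\asymp1+|\zeta|^2,\qquad LV\le C-cV,\qquad|\nabla_\eta V|^2+|\nabla_\eta G|^2\le CV,\label{LV}\\
|G-H|\le CV,\qquad|LG-\Pi|\le CV/a,\qquad\text{where }\Pi=c_1T_1-c_2T_2.\label{LG}
\end{gather}
\end{lem}

\begin{proof}
(a) Expansion of $L$. We have $\dot X=Y$ and $\dot Y=-X^3+F$, where
$$F=-5X-X\,y\cdot Ay-\tfrac12y\cdot By=O(a)\quad\text{on }\mathcal T.$$
Using $2x'^2+x^4=1$, we obtain on $\mathcal T$
\begin{align*}
La&=x'F/a=O(1),& L\tau&=a-xF/a^2=a+O(1/a),\\
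L\xi&=a\eta+O(|\xi|/a),& L\eta&=-ax^2A\xi-xB\xi-\Gamma\eta+O(|\xi|/a).
\end{align*}
Set
\begin{align*}
L_0&=\partial_\tau+\eta\cdot\nabla_\xi-x^2A\xi\cdot\nabla_\eta,\\
L_1&=-(xB\xi+\Gamma\eta)\cdot\nabla_\eta+\sum_{b=1,2}\gamma_bT_b\partial_{\eta_b}^2.
\end{align*}
Let $\Q$ be the space of real even polynomials in $\zeta$ of degree at most two, with smooth $4\ell$-periodic coefficients in $\tau$. If $Q,\tilde Q\in\Q$ and $L_0Q=0$, then
\begin{equation}\label{EXP}
L(Q+\tilde Q/a)=L_1Q+L_0\tilde Q+O\big((1+|\zeta|^2)/a\big)\quad\text{on }\mathcal T.
\end{equation}

(b) The auxiliary equation. For $\tau\in\R$ let
$$\alpha_j=\frac{\bar\varphi_j\,f_j\cdot\eta-\bar\varphi_j'\,f_j\cdot\xi}{\i\sqrt2}.$$
Then $L_0\alpha_j=0$ and $\alpha_j(\tau+4\ell,\zeta)=\bar\rho_j^{\,2}\alpha_j(\tau,\zeta)$. Moreover
$$f_j\cdot\xi=\sqrt2\,{\rm Re}(\alpha_j\varphi_j),\qquad f_j\cdot\eta=\sqrt2\,{\rm Re}(\alpha_j\varphi_j').$$
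So any $Q\in\Q$ is a polynomial in $(\alpha,\bar\alpha)$, and $L_0$ acts by differentiating its coefficients in $\tau$. Let $\<Q\>$ be obtained by replacing these coefficients by their means.

Each coefficient $\psi$ satisfies $\psi(\tau+4\ell)=\sigma\psi(\tau)$, where $|\sigma|=1$ depends only on the monomial. If $\sigma=1$, then $\psi-\<\psi\>$ has a periodic primitive. If $\sigma\ne1$, then $\<\psi\>=0$, and $(\sigma-1)^{-1}\int_\tau^{\tau+4\ell}\psi$ is a primitive with the same multiplier. Therefore
\begin{equation}\label{AV}
Q-\<Q\>\in L_0\Q,\qquad Q\in\Q.
\end{equation}

(c) The averaged operator. By Lemma \ref{L2}(1), the functions
$$n_j=|\alpha_j|^2,\qquad\mathcal J=2\beta\,{\rm Im}(\bar\alpha_1\alpha_2)$$
belong to $\Q\cap\ker L_0$. We have
$$L_1\alpha_j=\frac\i2\bar\varphi_j\sum_m\Big\{x\,(f_j\cdot Bf_m)(\alpha_m\varphi_m+\bar\alpha_m\bar\varphi_m)+(f_j\cdot\Gamma f_m)(\alpha_m\varphi_m'+\bar\alpha_m\bar\varphi_m')\Big\},$$
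and the second order part of $L_1$ sends $\bar\alpha_j\alpha_m$ to $\varphi_j\bar\varphi_m\sum_b\gamma_bT_bf_{jb}f_{mb}$.

A coefficient has mean zero unless its multiplier under $\tau\mapsto\tau+2\ell$ is $1$. The multiplier of $x$ is $-1$, and $\rho_j\rho_m\ne\pm1$ for all $j,m$. Also $\bar\rho_j\rho_m=1$ only for $j=m$, and $\bar\rho_j\rho_m=-1$ only for $\{j,m\}=\{1,2\}$. Put
$$g_j=\sum_b\gamma_bf_{jb}^2>0,\qquad d_j=M_j\sum_b\gamma_bT_bf_{jb}^2.$$
Since $\<\bar\varphi_j\varphi_j'\>=\i$, the averages of $L_1\alpha_1$, $L_1\alpha_2$, $L_1\alpha_3$ are
$$-\tfrac12g_1\alpha_1+\i\beta\alpha_2,\qquad-\tfrac12g_2\alpha_2+\i\beta\alpha_1,\qquad-\tfrac12g_3\alpha_3.$$
Hence
\begin{equation}\label{MOM}
\begin{aligned}
\<L_1n_1\>&=d_1-g_1n_1-\mathcal J,&\<L_1n_2\>&=d_2-g_2n_2+\mathcal J,\\
\<L_1n_3\>&=d_3-g_3n_3,&\<L_1\mathcal J\>&=2\beta^2(n_1-n_2)-\tfrac12(g_1+g_2)\mathcal J.
\end{aligned}
\end{equation}
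The right-hand sides define an affine map of $(n_1,n_2,n_3,\mathcal J)\in\R^4$ with exactly one zero, so its linear part is invertible. With $\nu=4\beta^2/(g_1+g_2)$, the $n$-components of the zero are
$$\bar n_1=\frac{g_2d_1+\nu(d_1+d_2)}{g_1g_2+\nu(g_1+g_2)},\qquad\bar n_2=\frac{g_1d_2+\nu(d_1+d_2)}{g_1g_2+\nu(g_1+g_2)},\qquad\bar n_3=\frac{d_3}{g_3}.$$

(d) Construction of $V$ and $G$. Let $N=n_1+n_2+n_3\asymp|\zeta|^2$. By \eqref{AV} and \eqref{MOM} there is $\tilde N\in\Q$ with
$$L_1N+L_0\tilde N=\sum_j(d_j-g_jn_j).$$
Set $V=1+N+\tilde N/a$.

Next, $LH=\sum_b\gamma_b(T_b-\eta_b^2)$ belongs to $\Q$. The same inspection of multipliers gives
$$\<LH\>=\Pi-\sum_jg_jK_j(n_j-\bar n_j),\qquad\Pi:=\sum_b\gamma_bT_b-\sum_jg_jK_j\bar n_j.$$
By the invertibility in (c), some linear combination $Q$ of $n_1,n_2,n_3,\mathcal J$ satisfies $\<L_1Q\>=\sum_jg_jK_j(n_j-\bar n_j)$. By \eqref{AV} there is $\tilde Q\in\Q$ with
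$$LH+L_1Q+L_0\tilde Q=\Pi.$$
Set $G=H+Q+\tilde Q/a$. For large $a_0$, the estimates \eqref{LV} and \eqref{LG} follow from these definitions and \eqref{EXP}.

(e) The sign. The constant $\Pi$ is linear in $(T_1,T_2)$, say $\Pi=c_1T_1-c_2T_2$. To compute $c_1$, put $(T_1,T_2)=(1,0)$ in the formulas, so that $d_j=\gamma_1f_{j1}^2M_j$. Let $\gamma_1,\gamma_2\to0$ with their ratio fixed. Since $\beta\neq0$, both $\bar n_1$ and $\bar n_2$ tend to $(d_1+d_2)/(g_1+g_2)$, which depends only on this ratio. Thus
$$\frac{c_1}{\gamma_1}\to1-f_{31}^2M_3K_3-(f_{11}^2M_1+f_{21}^2M_2)\frac{g_1K_1+g_2K_2}{g_1+g_2}.$$
As $\gamma_1/\gamma_2\to0$, the right-hand side tends to $\Lambda>0$. So $c_1>0$ if first the ratio and then the frictions are chosen small enough.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T2}]
Take the parameters from Lemmas \ref{L2} and \ref{L3}, and let $\Pi>0$.

(a) H\"ormander's condition. As in Section 2, $\partial_{p_b},\partial_{q_b}\in\mathfrak g$ for $b=1,2$. Bracket $X_0$ three times, respectively twice, with $\partial_{q_b}$. Modulo $\partial_{p_1},\partial_{p_2}$ this gives a non-zero multiple of $\partial_{p_3}+\partial_{p_4}$, respectively
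$$W_b'''(q_b-q_3)\partial_{p_3}-W_b'''(q_4-q_b)\partial_{p_4}.$$
The difference of the last two coefficients is $12\kappa(q_4-q_3)+3$ for $b=1$, and $12\delta(q_4-q_3)$ for $b=2$. These never vanish together. So at every point all $p$-directions are spanned by fields of the form $w(q)\cdot\nabla_p\in\mathfrak g$. The bracket of such a field with $X_0$ has $q$-component $w(q)$. This proves $(A_3)$.

(b) Escape from high energy. Start in $O=\{a>a_1,\ |\zeta|<1\}$ with $a_1$ large, and let $R=H(z_0)$. Write $V_t=V(z_t)$, and similarly for $H$ and $G$. Let $\sigma$ be the first time at which
$$V_t\ge(R+t)^{1/8},\qquad\text{or}\quad H_t\le\tfrac12(R+\Pi t),\qquad\text{or}\quad z_t\in\partial\mathcal T.$$
Up to $\sigma$ we have $a\ge c(R+t)^{1/4}$ and $|\zeta|\le C(R+t)^{1/16}$. So the third case is impossible for large $a_1$.

By \eqref{LV}, $LV^{16}\le C_0$ on $\mathcal T$ for some $C_0>0$. Hence
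$$(R+t)^{-2}V_t^{16}+C_0(R+t)^{-1},$$
stopped at $\sigma$, is a non-negative supermartingale. It is at least $1$ in the first case, which therefore has probability at most $C/R$.

Let $\mathcal M$ be the martingale part of $G_{t\wedge\sigma}$. By \eqref{LV}, its quadratic variation has density at most $C(R+t)^{1/8}$. By Doob's inequality, with probability at least $1-CR^{-3/8}$,
$$\sup_{t\ge0}\Big|\int_0^t(R+s)^{-3/4}\,\d\mathcal M_s\Big|\le1.$$
On this event, integration by parts gives $|\mathcal M_t|\le2(R+t)^{3/4}$ for all $t$. Since $V/a\le C(R+t)^{-1/8}$ before $\sigma$, It\^o's formula and \eqref{LG} then yield
$$|H_t-R-\Pi t|\le C(R+t)^{7/8},\qquad t\le\sigma.$$
For large $R$ this excludes the second case. So, for the event $\mathcal A=\{H_t/t\to\Pi\}$ and large $a_1$,
\begin{equation}\label{ESC}
\P_z(\mathcal A)\ge1-CH(z)^{-3/8}\ge\tfrac12,\qquad z\in O.
\end{equation}

(c) The set $O$ can be reached from every point. We compare with equilibrium, an idea taken from \cite{Ha2,CEHR}. Let
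$$\mathcal N=\{z:P_t(z,O)=0\text{ for all rational }t>0\}.$$
Replacing $(\gamma_2,T_2)$ by $(\gamma_2T_2/T_1,T_1)$ preserves the noise and changes only the drift of $p_2$. Both equations are non-explosive, so by Girsanov's theorem and localization they have the same set $\mathcal N$. In this step we may therefore assume $T_1=T_2$.

By the Markov property, $P_11_{\mathcal N}\ge1_{\mathcal N}$. Invariance of the Gibbs measure forces equality Lebesgue almost everywhere. By (a), $P_11_{\mathcal N}$ is continuous. It thus takes only the values $0$ and $1$, and is constant. Continuity of paths gives $\mathcal N\cap O=\emptyset$, so the constant is $0$ and $\mathcal N=\emptyset$.

(d) Return to the original parameters and let $u(z)=\P_z(\mathcal A)$. The event $\mathcal A$ is shift invariant, so $u=P_tu$. Hence $u$ is continuous by (a), and strictly positive by (c) and \eqref{ESC}. By martingale convergence, $u(z_t)\to1_{\mathcal A}$ almost surely.

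On $\mathcal A$ we have $H_t\to\infty$. On its complement $u(z_t)\to0$, so $z_t$ eventually stays outside any given compact set, and again $H_t\to\infty$. Thus $P_t(z,K)\to0$ for every $z$ and every compact $K$. An invariant probability measure would then vanish on all compact sets, which is impossible.
\end{proof}

\end{document}
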